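# Estimates for Radon transforms and the degree of the polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the $L^p$ norms of the maximal function and the Hilbert transform along $(t,t^2,\dots,t^d)$ grow with $d$. For every $p\in(1,\infty)$ they are comparable to $(\log d)^{1/p}$ and $\log d$, respectively. The upper bounds hold for all polynomial curves of degree $d$. As an application, we obtain a logarithmic bound for maximal singular Radon transforms with kernels in $L\log L$.

*2020 Mathematics Subject Classification.* 42B20, 42B25.

## 1. Introduction

Let $P:\mathbb R\to\mathbb R^N$ be a nonconstant polynomial mapping of degree $d$. The maximal function and the Hilbert transform along $P$ are
$$M_Pf(x)=\sup_{R>0}\frac1{2R}\int_{-R}^R|f(x-P(t))|\,dt,\qquad H_Pf(x)=\mathrm{p.v.}\int_{\mathbb R}f(x-P(t))\,\frac{dt}t .$$
Let $H_P^*f$ be the supremum of the absolute values of the truncations of $H_Pf$ to $\epsilon<|t|<R$. For the moment curve $P(t)=(t,\dots,t^d)$ in $\mathbb R^d$ we write $M_d$, $H_d$ and $H_d^*$.

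These operators are bounded on $L^p$ for $1<p<\infty$, with bounds depending only on $p$ and $d$; see Stein–Wainger [14], Duoandikoetxea–Rubio de Francia [2] and Stein [13, Chap. XI]. Our subject is the dependence on $d$. Confirming a conjecture of Carbery, Wainger and Wright, Parissis [9] proved for $d\ge2$ that
$$c\log d\le\sup_{Q}\Big|\mathrm{p.v.}\int_{\mathbb R}e^{iQ(t)}\frac{dt}t\Big|\le C\log d,\tag{1.1}$$
where $Q$ ranges over the real polynomials of degree at most $d$. This determines the order of $\|H_d\|_{2\to2}$. In [10] he proved $\|M_d\|_{2\to2}\le C\log d$.

To our knowledge, it has remained open whether $\|M_d\|_{p\to p}$ is bounded independently of $d$. We also know of no earlier bound by a power of $\log d$ for $M_d$ when $p<2$, or for $H_d$ when $p\ne2$. The two theorems below give the exact orders of growth.

Let $\Gamma$ be the set of degrees of the nonconstant monomials in $P$. Let $\ell=\ell(P)$ be the number of intervals $[2^{a-1},2^a)$, $a=1,2,\dots$, that meet $\Gamma$. Thus $\ell\le\log_2(2d)$.

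**Theorem 1.** *For $1<p<\infty$,*
$$\|M_Pf\|_{p}\le C_p\,\ell^{1/p}\|f\|_{p},$$
*where $C_p$ depends only on $p$. For $d\ge2$,*
$$c(\log d)^{1/p}\le\|M_d\|_{p\to p}\le C_p(\log d)^{1/p}.$$

In particular, no dimension-free bound holds for finite $p$, and the estimate of [10] improves to $\sqrt{\log d}$.

**Theorem 2.** *For $1<p<\infty$,*
$$\|H_P^*f\|_{p}\le C_p\,\ell\,\|f\|_{p},$$
*where $C_p$ depends only on $p$. For $d\ge2$, the $L^p$ norms of $H_d$ and $H_d^*$ lie between $c\log d$ and $C_p\log d$.*

The lower bound in Theorem 2 comes from (1.1). The upper bound is what we prove.

In Section 4 we use the method of Sato [11], who builds on Al-Salman–Pan [1]. He matches the ratio of a Littlewood–Paley decomposition to the decay exponent of a Fourier transform, so that each step gains a fixed factor however small the exponent is. The standard anisotropic dilations in Sections 2 and 3 have a similar effect: for degrees between $D/2$ and $D$, the exponent is about $1/D$ and we use ratios between $2^{D/2}$ and $2^D$. For rough kernels in $L^q$, we use the ratio $2^{\lceil q'\rceil}$. The dyadic grouping of the degrees is due to Parissis [9, 10], and removing the high degrees by low-frequency cutoffs follows Fan–Pan [3].

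The main new point is the passage from $L^2$ to $L^p$ without losing a power of $\ell$. In place of the bootstrap of [2], we use a weighted quadratic energy, of the kind used for the $g$-function in [12, Chap. IV]. It is additive over the groups of degrees, and on average it does not increase under convolution with a probability measure. Our Littlewood–Paley pieces are martingale differences both in the scale and in the group of degrees. We use the random grids of [7]; for comparisons between Radon averages and martingales, see also [6].

Sections 2 and 3 contain the proofs of Theorems 1 and 2. In Section 4 we treat rough kernels in several variables and extend the $L^2$ estimate of Papadimitrakis–Parissis [8] to $L^p$. Constants may change from line to line, but they never depend on $P$, $\Gamma$, $d$ or $N$.

## 2. Proof of Theorem 1

We use two standard facts.

*Transference* (see [13, Chap. XI]). Let $\{\lambda_a\}$ be a countable family of compactly supported finite measures on a Euclidean space, and let $L$ be a linear map into $\mathbb R^N$. Then the $L^p$ norm of $f\mapsto\sup_a|(L_*\lambda_a)*f|$ is at most that of $f\mapsto\sup_a|\lambda_a*f|$. For a finite subfamily, apply the latter bound to $u\mapsto f(x+Lu)$ restricted to a cube, integrate in $x$, divide by the volume of the cube, and let the cube grow.

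*Interpolation* [5, Theorem 1.4.19]. Suppose a sublinear operator has restricted weak types $(p_0,p_0)$ and $(p_1,p_1)$, $p_0\neq p_1$, with constants $K_0$ and $K_1$. If $1/p=(1-\vartheta)/p_0+\vartheta/p_1$ with $0<\vartheta<1$, then its $L^p$ norm is at most $C(p,p_0,p_1)K_0^{1-\vartheta}K_1^\vartheta$.

After a translation, $P(0)=0$. Put $\gamma(t)=(t^\nu)_{\nu\in\Gamma}$. Then $P(\pm t)=L^\pm\gamma(t)$ for linear maps $L^\pm:\mathbb R^\Gamma\to\mathbb R^N$. Define probability measures on $\mathbb R^\Gamma$ by
$$\mu_k*f(x)=\frac1{\log2}\int_{2^{k-2}}^{2^{k-1}}f(x-\gamma(t))\,\frac{dt}t,\qquad k\in\mathbb Z .$$
Split $\Gamma$ into nonempty groups $\Gamma_m=\Gamma\cap[D_m/2,D_m)$, $1\le m\le\ell$, where $2\le D_1<\dots<D_\ell$ are powers of $2$. Set $S_m=\Gamma_{m+1}\cup\dots\cup\Gamma_\ell$.

The following decomposition is the basis of both theorems.

**Lemma 1.** *Let $1<r\le2$, and let $F\subset\mathbb R^\Gamma$ have finite measure. There are nonnegative functions $v$ and $w_k$ such that*
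$$\mu_k*\chi_F\le v+w_k,\qquad\|v\|_r^r\le C_r|F|,\qquad\sum_k\|w_k\|_r^r\le C_r\,\ell\,|F|.\tag{2.1}$$

We first construct the averaging operators used in its proof. For later use, we index the coordinates by
$$\mathcal I=\{\alpha\in\mathbb N_0^n:|\alpha|\in\Gamma\}.$$
Until Section 4 we only need $n=1$, for which $\mathcal I=\Gamma$.

On each coordinate axis choose an independent random dyadic grid. Its intervals of length $2^k$ are the standard ones translated by $\sum_{a<k}2^a\omega_a$, where the $\omega_a\in\{0,1\}$ are independent fair bits. The law of the grids is translation invariant. We denote expectation over the grids by $\mathbb E$.

For $S\subset\mathcal I$, let $A_k^S$ average in each variable $x_\alpha$, $\alpha\in S$, over the grid interval of length $2^{k|\alpha|}$ containing it. Products of such operators, including the identity, will be called *averaging operators*. They are commuting conditional expectations. We write $B\le B'$ if $BB'=B$.

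The operator $\mathbb EA_k^S$ is convolution with a probability measure $\Phi_k^S$. In each variable $x_\alpha$, $\alpha\in S$, it has the density $s^{-1}(1-|x_\alpha|/s)_+$ with $s=2^{k|\alpha|}$. Hence
$$\widehat\Phi{}_k^S(\xi)=\prod_{\alpha\in S}\varphi(2^{k|\alpha|}\xi_\alpha),\qquad\varphi(u)=\Big(\frac{\sin\pi u}{\pi u}\Big)^2 .$$
Put $\rho_S(\xi)=\max_{\alpha\in S}|\xi_\alpha|^{1/|\alpha|}$. We have $\varphi(u)\le\min(1,u^{-2})$ and $1-\varphi(u)\le Cu^2$, and at most $(\nu+1)^n$ coordinates have degree $\nu$. Therefore
$$\widehat\Phi{}_k^S\le\min\big(1,(2^k\rho_S)^{-2}\big),\qquad1-\widehat\Phi{}_k^S\le C_n(2^k\rho_S)^2 .\tag{2.2}$$
The second inequality is trivial unless $2^k\rho_S\le1/2$, and then it follows by summing over $\alpha$. Since $\varphi(2u)\le\varphi(u)$, we obtain
$$0\le\widehat\Phi{}_k^S-\widehat\Phi{}_{k+1}^S\le C_n\min\big(2^k\rho_S,(2^k\rho_S)^{-1}\big)^2 .\tag{2.3}$$
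For $n=1$ we abbreviate $A_k=A_k^\Gamma$ and $\Phi_k=\Phi_k^\Gamma$. Doob's inequality gives
$$\Big\|\sup_k\Phi_k*|f|\Big\|_p\le p'\|f\|_p,\qquad p'=p/(p-1).\tag{2.4}$$

For $B\le B'$, $1<r\le2$ and $0\le u\in L^1\cap L^\infty$, define
$$\mathcal E_r(u;B,B')=\int|(B'-B)u|^2\,\big((B'+B)u\big)^{r-2}\,dx .$$
The integrand is taken to be zero where $(B'+B)u=0$. For $a,b\ge0$,
$$a^r-b^r-rb^{r-1}(a-b)\asymp_r(a-b)^2(a+b)^{r-2}.$$
Indeed, both sides are homogeneous of degree $r$, and on $a+b=1$ they vanish only at $a=b$, exactly to second order. Since $\int(Bu)^{r-1}(B'-B)u=0$, it follows that
$$\mathcal E_r(u;B,B')\asymp_r\|B'u\|_r^r-\|Bu\|_r^r .\tag{2.5}$$

**Lemma 2.** *Let $B_1\le B_1'\le B_2\le\dots\le B_K'$ be averaging operators, and let $0\le g_1\le\dots\le g_K\le\chi_G$ with $|G|<\infty$. Put $z_a=|(B_a'-B_a)g_a|^2$ and $\zeta_a=z_a+B_az_a$. For every choice of the grids, $1<r\le2$ and $s\ge1$,*
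$$\sum_a\mathcal E_r(g_a;B_a,B_a')\le C_r|G|,\tag{2.6}$$
$$\int\Big(\sum_a\zeta_a\Big)^s\le C_s\int\sum_a\zeta_a,\qquad\int\sum_a\zeta_a\le C|G|.\tag{2.7}$$

*Proof.* Since $B_a'g_a\le B_a'B_{a+1}g_{a+1}$, we have $\|B_a'g_a\|_r\le\|B_{a+1}g_{a+1}\|_r$. Thus (2.5) and telescoping give (2.6). The case $r=2$ gives the last inequality in (2.7).

The remaining inequality is the usual energy inequality for martingales (see [4]). For $b>a$,
$$B_a'z_b=B_a'\big[(B_b'g_b)^2-(B_bg_b)^2\big],$$
and Jensen's inequality gives $B_a'(B_b'g_b)^2\le B_a'(B_{b+1}g_{b+1})^2$ for $b<K$. Hence $B_a'\sum_{b>a}z_b\le1$. As $z_a\le1$, we get $B_a'\sum_{b\ge a}\zeta_b\le4$.

For integer $s$, bound $(\sum\zeta_a)^s$ by $s!\sum_{a_1\le\dots\le a_s}\zeta_{a_1}\cdots\zeta_{a_s}$. Since $B_a'\zeta_a=\zeta_a$, we can remove the last index by conditioning, and repeat. This gives $C_s=s!\,4^{s-1}$. For other $s$, use $Z^s\le Z+Z^{\lceil s\rceil}$. ∎

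**Lemma 3.** *Let $\lambda$ be a probability measure and $|\sigma|\le\lambda$. With $B,B',r,u$ as in (2.5),*
$$\mathbb E\int|(B'-B)(\sigma*u)|^2\big((B'+B)(\lambda*u)\big)^{r-2}dx\le\mathbb E\,\mathcal E_r(u;B,B').$$

*Proof.* Write $u_y=u(\cdot-y)$, $X_y=(B'-B)u_y$ and $W_y=(B'+B)u_y$. The Cauchy–Schwarz inequality and the concavity of $t^{2-r}$ give
$$\Big|\int X_y\,d\sigma(y)\Big|^2\le\int|X_y|^2W_y^{r-2}\,d\lambda(y)\cdot\Big(\int W_y\,d\lambda(y)\Big)^{2-r}.$$
The left side of the lemma is therefore at most $\int\mathbb E\,\mathcal E_r(u_y;B,B')\,d\lambda(y)$. By translation invariance of the grids, this integrand does not depend on $y$. ∎

We also need the classical estimates of Vinogradov type, with constants independent of the degree. Write $\|\psi\|$ for the largest absolute value of a coefficient of a polynomial $\psi$.

**Lemma 4.** *Let $\psi\ne0$ be a real polynomial on $\mathbb R^n$ of degree at most $D$, where $D\ge1$. Then*
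$$\big|\{y\in[-1,1]^n:|\psi(y)|\le\epsilon\|\psi\|\}\big|\le C_n\epsilon^{1/(nD)}.\tag{2.8}$$
*If $n=1$ and $\psi(0)=0$, then for every interval $J\subset[0,1]$,*
$$\Big|\int_Je^{i\psi(t)}dt\Big|\le C\|\psi\|^{-1/(2D)}.\tag{2.9}$$

*Proof.* Let $n=1$, and let $E$ be the set in (2.8), with $|E|>0$. Choose $t_0<\dots<t_D$ in $E$ with $t_b-t_a\ge(b-a)|E|/D$ for $b>a$. Lagrange interpolation gives
$$1\le\epsilon\,2^D\Big(\frac D{|E|}\Big)^D\sum_{a=0}^D\frac1{a!(D-a)!}\le\epsilon\Big(\frac{4e}{|E|}\Big)^D .$$

For $n>1$, normalize $\|\psi\|=1$ and expand in powers of $y_n$. One coefficient $\psi_a(y_1,\dots,y_{n-1})$ has norm $1$. Apply induction to the set where $|\psi_a|\le\epsilon^{(n-1)/n}$, and the one-dimensional estimate in $y_n$ elsewhere. This proves (2.8).

For (2.9), we may assume $\kappa=\|\psi\|\ge4^D$. Since $\|\psi'\|\ge\kappa$, the set where $|\psi'|\le\kappa^{1/2}$ has measure at most $C\kappa^{-1/(2D)}$. The rest of $J$ consists of at most $3D$ intervals on which $\psi'$ is monotone and $|\psi'|\ge\kappa^{1/2}$. By integration by parts, they contribute at most
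$$CD\kappa^{-1/2}\le CD\,2^{1-D}\kappa^{-1/(2D)}\le C\kappa^{-1/(2D)}.\qquad∎$$

*Proof of Lemma 1.* For $k\in\mathbb Z$, $1\le m\le\ell$ and $j\ge0$, set
$$B_{k,m,j}=A_k^{S_m}A_{k-j}^{\Gamma_m},\qquad Q_{k,m,j}=\mathbb E\,(B_{k,m,j+1}-B_{k,m,j}).$$
These averaging operators are ordered in two ways:
$$B_{k,m,j}\le B_{k,m,j+1}\le B_{k-1,m,j},\qquad B_{k,m,j}\le B_{k,m+1,0},\tag{2.10}$$
where $B_{k,\ell+1,0}$ is the identity. Also $B_{k,1,0}=A_k$, and $B_{k,m,j}\to B_{k,m+1,0}$ strongly in $L^r$ as $j\to\infty$. The multiplier of $Q_{k,m,j}$ is
$$\widehat Q_{k,m,j}=\widehat\Phi{}_k^{S_m}\big(\widehat\Phi{}_{k-j-1}^{\Gamma_m}-\widehat\Phi{}_{k-j}^{\Gamma_m}\big)\ge0 .$$

We claim that
$$\sum_k\widehat Q_{k,m,j}\big(|\widehat\mu_k|^2+|\widehat\Phi_k|^2\big)\le C2^{-j/2}\quad\text{a.e.}\tag{2.11}$$
Write $\rho=\rho_{\Gamma_m}(\xi)$ and $Z=\max_{\nu\in S_m}2^{k\nu}|\xi_\nu|$, with $Z=0$ if $m=\ell$. After rescaling,
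$$\widehat\mu_k(\xi)=\frac1{\log2}\int_{1/4}^{1/2}e^{i\psi(t)}h(t)\,dt,$$
where
$$\psi(t)=-2\pi\sum_{\nu\in\Gamma\setminus S_m}2^{k\nu}\xi_\nu t^\nu,\qquad h(t)=t^{-1}\exp\Big(-2\pi i\sum_{\nu\in S_m}2^{k\nu}\xi_\nu t^\nu\Big).$$
On $[1/4,1/2]$ we have $|h|+|h'|\le C(1+Z)$. The degree of $\psi$ is less than $D_m$. If $2^k\rho\ge1$, then $\|\psi\|\ge(2^k\rho)^{D_m/2}$. The powers of $D_m$ therefore cancel in (2.9), and integration by parts gives
$$|\widehat\mu_k(\xi)|\le C(1+Z)(2^k\rho)^{-1/4}.$$
This is also true, trivially, when $2^k\rho<1$.

Now $\widehat\Phi{}_k^{S_m}\le\min(1,Z^{-2})$, and $|\widehat\Phi_k|^2\le(2^k\rho)^{-1/2}$ by (2.2). With $t_k=2^{k-j}\rho$, (2.3) bounds the sum in (2.11) by
$$C\sum_k\min(t_k,t_k^{-1})^2\,(2^jt_k)^{-1/2}\le C2^{-j/2}.$$
This proves the claim.

Put $u_k=\mu_k*\chi_F$ and
$$e_r(m,j)=\sum_k\mathbb E\,\mathcal E_r(u_k;B_{k,m,j},B_{k,m,j+1}).$$
Let $r_0=(1+r)/2$. Lemma 3, (2.10) and (2.6) give $e_{r_0}(m,j)\le C_r|F|$. Since $B_{k,m,j+1}-B_{k,m,j}$ is an orthogonal projection, Plancherel's theorem and (2.11) give $e_2(m,j)\le C2^{-j/2}|F|$. Write $r=(1-\vartheta)r_0+2\vartheta$, where $\vartheta>0$. By Hölder's inequality,
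$$e_r(m,j)\le C_r2^{-\vartheta j/2}|F|.$$
For each $k$, apply (2.5) and telescope in $j$ and $m$. Summing over $k$, we get
$$\sum_k\mathbb E\big(\|u_k\|_r^r-\|A_ku_k\|_r^r\big)\le C_r\sum_{m=1}^\ell\sum_{j\ge0}e_r(m,j)\le C_r\,\ell\,|F|.\tag{2.12}$$

Define $w_k=\mathbb E(u_k-2A_ku_k)_+$, so that $u_k\le2\Phi_k*u_k+w_k$. For $a,b\ge0$ we have $(a-2b)_+^r\le C(a-b)^2(a+b)^{r-2}$. Thus Jensen's inequality, (2.5) with $B'$ the identity, and (2.12) give the required bound for $\sum\|w_k\|_r^r$.

It remains to majorize $\Phi_k*u_k$. If $|y|\le\epsilon s$ and $\tilde s=(1+\epsilon)s$, then
$$s^{-1}(1-|x-y|/s)_+\le(1+\epsilon)^2\,\tilde s^{-1}(1-|x|/\tilde s)_+ .$$
On the support of $\mu_k$ we have $|y_\nu|\le2^{-\nu}2^{k\nu}$, and $\prod_{\nu\ge1}(1+2^{-\nu})^2\le e^2$. Hence $\Phi_k*\mu_k\le e^2\widetilde\Phi_k$, where $\widetilde\Phi_k$ is the image of $\Phi_k$ under the fixed map $x\mapsto((1+2^{-\nu})x_\nu)_\nu$. By (2.4), we may take $v=2e^2\sup_k\widetilde\Phi_k*\chi_F$. ∎

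We can now finish the proof of Theorem 1. Lemma 1 gives
$$\Big\|\sup_k\mu_k*\chi_F\Big\|_r^r\le C_r\,\ell\,|F|.$$
Choose $r<p$ and interpolate with the trivial $L^\infty$ bound to obtain
$$\Big\|\sup_k\mu_k*|f|\Big\|_p\le C_p\,\ell^{1/p}\|f\|_p .\tag{2.13}$$
Since $M_Pf\le C\sum_\pm\sup_k(L^\pm_*\mu_k)*|f|$, transference proves the upper bound.

For the lower bound, consider the real polynomial
$$P(t)=\sum_{\nu=1}^d\frac{(1-t)^\nu}\nu .$$
For $1/d\le t\le1$, the power series of the logarithm gives
$$0\le\log(1/t)-P(t)\le\frac1{(d+1)t}\le1 .$$
Let $0\le x\le\log d-1$ and $R=e^{-x}$. Then $|x-P(t)|\le1$ for $R/e\le t\le R$, so $M_P\chi_{[-1,1]}(x)\ge1/4$. By transference,
$$\|M_d\|_{p\to p}\ge\|M_P\|_{p\to p}\ge\tfrac14\big((\log d-1)/2\big)^{1/p}\qquad(d\ge3).$$
Together with $\|M_d\|_{p\to p}\ge1$, this proves Theorem 1. ∎

## 3. Proof of Theorem 2

Let $\Lambda\ge1$. By a *table* we mean a family of pairs of averaging operators $B_{k,m}\le B'_{k,m}$, indexed by $k\in\mathbb Z$ and $1\le m\le m_0\le\Lambda$, such that
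$$B'_{k,m}\le B_{k-1,m},\qquad B'_{k,m}\le B_{k,m+1}\quad(m<m_0).$$
Lemma 2 applies to each column ($m$ fixed, $k$ decreasing) and to each row ($k$ fixed, $m$ increasing). Put $\Delta_{k,m}=B'_{k,m}-B_{k,m}$ and $Q_{k,m}=\mathbb E\Delta_{k,m}$.

**Lemma 5.** *Let $\lambda_k$ be probability measures which satisfy (2.1) for all $r$ and $F$, with $\Lambda$ in place of $\ell$. Let $\sigma_k$ be real measures with $|\sigma_k|\le\lambda_k$. Suppose that a table satisfies*
$$\sum_k\widehat Q_{k,m}|\widehat\sigma_k|^2\le\epsilon^2\quad\text{a.e., for each }m .$$
*Then, for $1<p<\infty$, there is $\vartheta=\vartheta(p)>0$ such that*
$$\Big\|\sup_{a\le b}\Big|\sum_{k=a}^b\sum_mQ_{k,m}(\sigma_k*f)\Big|\Big\|_p\le C_p\,\Lambda\,\epsilon^\vartheta\|f\|_p .$$
*The constant depends only on $p$ and on the constants $C_r$ in (2.1).*

*Proof.* By monotone convergence we may restrict $k$ to a finite interval. It then suffices to estimate
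$$Uf=\sup_b\Big|\sum_{k\le b}\sum_mQ_{k,m}(\sigma_k*f)\Big| .$$

Fix $m$ and let $Y=\sum_k\Delta_{k,m}(\sigma_k*f)$. Its terms are orthogonal, so $\mathbb E\|Y\|_2^2\le\epsilon^2\|f\|_2^2$. Its partial sum over $k\le b$ is $Y-B_{b,m}Y$. Doob's inequality and summation over $m$ give
$$\|Uf\|_2\le3\Lambda\epsilon\|f\|_2 .\tag{3.1}$$

Next let $0\le f_k\le\chi_F$ and $0\le g_k\le\chi_G$ be nonincreasing in $k$ and independent of the grids. We show that
$$\sum_{k,m}\big|\langle Q_{k,m}(\sigma_k*f_k),g_k\rangle\big|\le C_r\,\Lambda\,|F|^{1/r}|G|^{1/r'},\qquad1<r<\infty .\tag{3.2}$$
The operators $Q_{k,m}$ are self-adjoint convolutions, and (2.1) is preserved by reflecting the measures. Interchanging the two sequences, we may therefore assume $r\le2$.

Set
$$W_{k,m}=(B'_{k,m}+B_{k,m})(\lambda_k*f_k),\qquad z_{k,m}=|\Delta_{k,m}g_k|^2,\qquad\zeta_{k,m}=z_{k,m}+B_{k,m}z_{k,m}.$$
Each pairing in (3.2) equals $\mathbb E\langle\Delta_{k,m}(\sigma_k*f_k),\Delta_{k,m}g_k\rangle$. By the Cauchy–Schwarz inequality, the left side is at most $I_1^{1/2}I_2^{1/2}$, where
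$$I_1=\mathbb E\sum_{k,m}\int|\Delta_{k,m}(\sigma_k*f_k)|^2W_{k,m}^{r-2},\qquad I_2=\mathbb E\sum_{k,m}\int z_{k,m}W_{k,m}^{2-r}.$$
Lemma 3 and (2.6), applied to each column, give $I_1\le C_r\Lambda|F|$.

To estimate $I_2$, fix the grids. Applying (2.7) to the columns gives
$$\Big\|\sum_{k,m}\zeta_{k,m}\Big\|_{r'}\le C_r\Lambda|G|^{1/r'},\qquad\sum_{k,m}\int\zeta_{k,m}\le C\Lambda|G| .$$
Applying (2.7) to the rows, and then using the last inequality, gives
$$\sum_k\Big\|\sum_m\zeta_{k,m}\Big\|_{r'}^{r'}\le C_r\sum_{k,m}\int\zeta_{k,m}\le C_r\Lambda|G| .$$
Since $B'_{k,m}z_{k,m}=z_{k,m}$, we have $\int z_{k,m}W_{k,m}=\int\zeta_{k,m}(\lambda_k*f_k)$. Inserting $\lambda_k*f_k\le v+w_k$, we find
$$\begin{aligned}\sum_{k,m}\int z_{k,m}W_{k,m}&\le\|v\|_r\Big\|\sum_{k,m}\zeta_{k,m}\Big\|_{r'}+\Big(\sum_k\|w_k\|_r^r\Big)^{1/r}\Big(\sum_k\Big\|\sum_m\zeta_{k,m}\Big\|_{r'}^{r'}\Big)^{1/r'}\\&\le C_r\Lambda|F|^{1/r}|G|^{1/r'} .\end{aligned}$$
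Hölder's inequality now gives
$$I_2\le C_r(\Lambda|G|)^{r-1}\big(\Lambda|F|^{1/r}|G|^{1/r'}\big)^{2-r}=C_r\Lambda|F|^{2/r-1}|G|^{2/r'} .$$
This proves (3.2).

Take $f_k=\chi_F$, and let $G$ be a subset of $\{U\chi_F>t\}$ of finite measure. Choose a measurable maximizing index $b(x)$. Split $G$ into $G_+$ and $G_-$ according to the sign of the maximizing sum. Apply (3.2) to $g_k=\chi_{G_\pm}\chi_{\{k\le b(\cdot)\}}$ to get
$$t|G|\le C_r\Lambda|F|^{1/r}|G|^{1/r'}.$$
Thus $U$ has restricted weak type $(r,r)$ with constant $C_r\Lambda$ for all $1<r<\infty$. Interpolation with (3.1) proves the lemma. ∎

**Lemma 6.** *For $1<p<\infty$,*
$$\Big\|\sup_{a\le b}\Big|\sum_{k=a}^b(\mu_k-\Phi_k)*f\Big|\Big\|_p\le C_p\,\ell\,\|f\|_p .$$

*Proof.* Let $\sigma_k=(\mu_k-\Phi_k)/2$ and $\lambda_k=(\mu_k+\Phi_k)/2$. By Lemma 1 and (2.4), the $\lambda_k$ satisfy (2.1). For each $k$, with convergence in $L^p$,
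$$f=\sum_{j\ge0}\sum_{m=1}^\ell Q_{k,m,j}f+\sum_{j\ge0}(\Phi_{k+j}-\Phi_{k+j+1})*f .\tag{3.3}$$

For fixed $j$, the pairs $(B_{k,m,j},B_{k,m,j+1})$ form a table by (2.10). By (2.11), Lemma 5 applies with $\Lambda=\ell$ and $\epsilon^2=C2^{-j/2}$.

The pairs $(A_{k+j+1},A_{k+j})$ form a table with one column. When $2^k\rho_\Gamma\le1$,
$$|1-\widehat\mu_k|\le2\pi\sum_{\nu\ge1}2^{-\nu}(2^k\rho_\Gamma)^\nu\le C2^k\rho_\Gamma .$$
Together with (2.2) and $|\widehat\sigma_k|\le1$, this shows that $|\widehat\sigma_k|^2\le C2^k\rho_\Gamma$ everywhere. By (2.3),
$$\sum_k(\widehat\Phi_{k+j}-\widehat\Phi_{k+j+1})|\widehat\sigma_k|^2\le C2^{-j}.$$
So Lemma 5 applies to this table too, with $\Lambda=\ell$. Apply (3.3) to $\sigma_k*f$ and sum the two geometric series in $j$. ∎

The measure $\Phi_k$ is even in each variable, so $L^+_*\Phi_k=L^-_*\Phi_k$. Splitting a truncated integral into complete dyadic pieces and two end pieces, we obtain
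$$H_P^*f\le C\sum_\pm\Big(\sup_k(L^\pm_*\mu_k)*|f|+\sup_{a\le b}\Big|\sum_{k=a}^b\big(L^\pm_*(\mu_k-\Phi_k)\big)*f\Big|\Big).$$
The upper bound in Theorem 2 follows from (2.13), Lemma 6 and transference.

By (2.9), the integral defining the multiplier of $H_d$ converges at infinity locally uniformly in $\xi\ne0$. The multiplier is therefore continuous away from the origin, and (1.1) gives $\|H_d\|_{2\to2}\ge c\log d$. The $L^p$ norm of a convolution operator is at least its $L^2$ norm, and $|H_df|\le H_d^*f$. This proves Theorem 2. ∎

## 4. Estimates for rough kernels

Now let $P:\mathbb R^n\to\mathbb R^N$, $n\ge2$, be a nonconstant polynomial mapping of degree $d$. Define $\Gamma$ and $\ell$ as before, using total degrees. Let $d\theta$ be normalized surface measure on $S^{n-1}$. For $\Omega\in L^1(S^{n-1})$ with mean zero, put
$$T^*f(x)=\sup_{0<\epsilon<R}\Big|\int_{\epsilon<|y|<R}f(x-P(y))\frac{\Omega(y/|y|)}{|y|^n}\,dy\Big| .$$
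We write $\|\Omega\|_{L\log L}$ for the Luxemburg norm associated with $t\log(2+t)$.

**Theorem 3.** *For $1<p<\infty$ and $1<q\le2$,*
$$\|T^*f\|_p\le C_{p,n}\big(\ell\,\|\Omega\|_1+q'\|\Omega\|_q\big)\|f\|_p .$$

**Theorem 4.** *For $1<p<\infty$,*
$$\|T^*f\|_p\le C_{p,n}\big(\log(2d)\,\|\Omega\|_1+\|\Omega\|_{L\log L}\big)\|f\|_p .$$

Bounds for $L\log L$ kernels with unspecified dependence on the degree were obtained in [1, 11], where a radial factor is also allowed. Papadimitrakis and Parissis [8] bounded the multiplier of the principal value operator by $C\log d\,(1+\|\Omega\|_{L\log L})$. For fixed $n$, Theorem 4 extends their estimate to all $p$ and to maximal truncations. It also replaces the product by a sum.

*Proof of Theorem 3.* We may assume that $\Omega$ is real and $\|\Omega\|_q=1$. By translation and transference, we may also assume $P(y)=(y^\alpha)_{\alpha\in\mathcal I}$. Then $P(t\theta)=L_\theta\gamma(t)$, where $L_\theta u=(u_{|\alpha|}\theta^\alpha)_\alpha$. Put
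$$\Psi_k^\theta=(L_\theta)_*\Phi_k,\qquad\eta_k=\int\Omega(\theta)\Psi_k^\theta\,d\theta,\qquad V_\Omega f=\sup_{a\le a'}\Big|\sum_{k=a}^{a'}\eta_k*f\Big| .$$
In polar coordinates, the integral over $2^{k-2}<|y|<2^{k-1}$ is a constant multiple of $\int\Omega(\theta)((L_\theta)_*\mu_k)*f\,d\theta$. Write $\mu_k=(\mu_k-\Phi_k)+\Phi_k$. For each $\theta$, apply Lemma 6 to the first part and (2.13) to the incomplete annuli, using transference. This gives
$$\|T^*f\|_p\le C_{p,n}\,\ell\,\|\Omega\|_1\|f\|_p+C_n\|V_\Omega f\|_p .\tag{4.1}$$
It remains to prove the following estimate, in which the degree does not appear:
$$\|V_\Omega f\|_p\le C_{p,n}\,q'\|\Omega\|_q\|f\|_p .\tag{4.2}$$

Let $b=\lceil q'\rceil$ and $\rho=\rho_{\mathcal I}(\xi)$. We have
$$\widehat\Psi{}_k^\theta(\xi)=\prod_{\nu\in\Gamma}\varphi(\psi_\nu(\theta)),\qquad\psi_\nu(y)=2^{k\nu}\sum_{|\alpha|=\nu}\xi_\alpha y^\alpha .$$
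Since $|\psi_\nu(\theta)|\le(\nu+1)^n(2^k\rho)^\nu$ and $\Omega$ has mean zero, the argument for (2.2) gives $|\widehat\eta_k|\le C_n(2^k\rho)^2$.

For some $\nu$ we have $\|\psi_\nu\|=(2^k\rho)^\nu$. By (2.8) and homogeneity, the set $\{\theta:|\psi_\nu(\theta)|\le\epsilon\|\psi_\nu\|\}$ has measure at most $C_n\epsilon^{1/(n\nu)}$. Consequently
$$\int|\psi_\nu(\theta)|^{-1/(2n\nu)}\,d\theta\le C_n(2^k\rho)^{-1/(2n)} .$$
Use $\varphi(u)\le|u|^{-1/(2n\nu b)}$, Hölder's inequality and $b\ge q'$. Altogether,
$$|\widehat\eta_k(\xi)|\le C_n\min\big(1,(2^k\rho)^2,(2^k\rho)^{-1/(2nb)}\big).\tag{4.3}$$

Following [11], we pass to the lacunary ratio $2^b$. Set
$$\sigma_k=\frac1b\sum_{a=bk}^{b(k+1)-1}\eta_a,\qquad\lambda_k=\frac1{b\|\Omega\|_1}\sum_{a=bk}^{b(k+1)-1}\int|\Omega(\theta)|\Psi_a^\theta\,d\theta .$$
Since $\|\Omega\|_1\le1$, we have $|\sigma_k|\le\lambda_k$. By (2.4) and transference, the $\lambda_k$ satisfy (2.1) with $w_k=0$.

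For $j\in\mathbb Z$, consider the one-column table $(A^{\mathcal I}_{b(k+j+1)},A^{\mathcal I}_{b(k+j)})$, and denote its expected differences by $Q_k^{(j)}$. For $\xi\neq0$, choose $k_0$ with $2^{bk_0}\rho\le1<2^{b(k_0+1)}\rho$. By (2.2) and (4.3),
$$\widehat Q{}_k^{(j)}\le C_n2^{-|k+j-k_0|},\qquad|\widehat\sigma_k|\le C_n2^{-|k-k_0|/(2n)} .$$
Hence
$$\sum_k\widehat Q{}_k^{(j)}|\widehat\sigma_k|^2\le C_n2^{-|j|/(2n)},$$
uniformly in $q$. Apply Lemma 5 with $\Lambda=1$, and sum over $j$. Since $\sum_jQ_k^{(j)}$ is the identity,
$$\Big\|\sup_{a\le a'}\Big|\sum_{k=a}^{a'}\sigma_k*f\Big|\Big\|_p\le C_{p,n}\|f\|_p .$$
Finally, $V_\Omega f$ is at most $b$ times this maximal function plus $2b\int|\Omega(\theta)|\sup_k\Psi_k^\theta*|f|\,d\theta$. This proves (4.2). ∎

*Proof of Theorem 4.* Estimate (4.1) holds for every integrable $\Omega$. We extrapolate (4.2) as in [11].

Normalize $\|\Omega\|_{L\log L}=1$. Let $G_1=\{|\Omega|\le2\}$ and $G_m=\{2^{m-1}<|\Omega|\le2^m\}$ for $m\ge2$, and let $s_m$ be the measure of $G_m$. Let $\Omega_m$ be $\Omega\chi_{G_m}$ minus its mean. Then $\Omega=\sum\Omega_m$ in $L^1$. Considering separately $s_m\ge3^{-m}$ and $s_m<3^{-m}$, we get
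$$\|\Omega_m\|_{1+1/m}\le2^{m+1}s_m^{m/(m+1)}\le C2^m(s_m+3^{-m}).$$
Since $V_\Omega f\le\sum_mV_{\Omega_m}f$, (4.2) with $q=1+1/m$ yields
$$\|V_\Omega f\|_p\le C_{p,n}\sum_{m\ge1}m2^m(s_m+3^{-m})\|f\|_p\le C_{p,n}\|f\|_p .$$
Insert this in (4.1) and use $\ell\le\log_2(2d)$. ∎

**Remark.** The growth in Theorem 1 is caused by about $\ell$ exceptional scales at each point. Define
$$\widetilde Mf=\frac1\ell\sup_{k_1<\dots<k_\ell}\sum_{a=1}^\ell\mu_{k_a}*|f| .$$
By (2.1), $\widetilde M\chi_F\le v+(\ell^{-1}\sum_kw_k^r)^{1/r}$. Interpolation with $L^\infty$ gives $\|\widetilde Mf\|_p\le C_p\|f\|_p$ for $1<p<\infty$. Thus, once the $\ell$ largest dyadic averages at each point are discarded, the supremum of the others satisfies a dimension-free estimate.
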